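\documentclass[12pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*{\R}{{\mathbb R}}
\newcommand*{\Z}{{\mathbb Z}}
\newcommand*{\Sph}{{\mathbb S}}
\newcommand*{\Ecal}{{\mathcal E}}
\newcommand*{\Hcal}{{\mathcal H}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\loc}{{\mathrm{loc}}}
\newcommand*{\BV}{\mathrm{BV}}
\newcommand*{\RCD}{\mathrm{RCD}}
\newcommand*{\Om}{\Omega}
\newcommand*{\dOm}{\partial\Omega}
\newcommand*{\bDelta}{\boldsymbol{\Delta}}
\newcommand*{\nt}{\nabla^{\top}}
\newcommand*{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
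\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\begin{document}
\title{The strong maximum principle for minimal boundaries in RCD spaces, and continuity and uniqueness in the least gradient problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Simon's strong maximum principle in every $\RCD(K,N)$ space with $N<\infty$: two nested perimeter minimizing sets whose boundaries meet at a point coincide near that point. The space may be collapsed, and the point may be singular both for the space and for the two boundaries. It follows that functions of least gradient with continuous boundary values are continuous and are determined by these values, in any bounded domain free of closed minimal hypersurfaces. Thus the continuity and uniqueness theorem of Sternberg, Williams and Ziemer, which fails in general doubling spaces with a Poincar\'e inequality, holds under a synthetic lower bound on the Ricci curvature. Examples show that neither the curvature bound nor the Riemannian character of the space can be omitted.
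\end{abstract}

\section{Introduction}

Sternberg, Williams and Ziemer~\cite{SWZ} showed that the least gradient problem
\[
 \Div\frac{\nabla u}{|\nabla u|}=0\ \text{ in }\Om,\qquad u=f\ \text{ on }\dOm,
\]
has a solution for every continuous $f$ when $\Om\subset\R^n$ has boundary of positive mean curvature in a weak sense, and that the solution is unique and continuous. The superlevel sets of $u$ minimize perimeter, and $u$ is discontinuous exactly where the boundaries of two of them meet. Such meetings are controlled by the strong maximum principle of Simon~\cite{Si}, see also Moschen~\cite{Mo}: nested area minimizing boundaries that touch, even at a singular point, agree near that point. This principle was extended to stationary hypersurfaces in smooth manifolds in~\cite{SW,Il,Wi}.

Lahti, Mal\'y, Shanmugalingam and Speight~\cite{LMSS} asked which parts of the theorem of~\cite{SWZ} survive in a metric space with a doubling measure and a $1$-Poincar\'e inequality. They proved existence, and showed that continuity and uniqueness both fail already in the plane with a Lipschitz weight. They identified the missing ingredient as the strong maximum principle. The positive results in this direction require some smoothness of the space. For Euclidean weights of class $C^{1,1}$, Jerrard, Moradifam and Nachman~\cite{JMN} obtained uniqueness, and continuity in dimensions at most seven; they also gave counterexamples with weights of class $C^{1,\alpha}$. For weights of class $C^2$, Zuniga~\cite{Zu} deduced continuity in all dimensions from Simon's theorem.

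Meanwhile, Mondino and Semola~\cite{MS} began a theory of minimal boundaries in $\RCD(K,N)$ spaces, the Riemannian metric measure spaces with Ricci curvature at least $K$ and dimension at most $N$. The class includes Ricci limit spaces, Alexandrov spaces and weighted manifolds. They proved a Laplacian comparison for the distance from a minimizer, extended to collapsed spaces in~\cite{GMS}. Theorems of Frankel type, which force two such boundaries to meet, can be found in~\cite{MS,Ke}. They do not describe what happens where the boundaries meet.

The main theorem of this paper, Theorem~\ref{thm:main}, is the strong maximum principle in this class of spaces.
\begin{quote}
\emph{Let $F\subset E$ minimize perimeter in an open subset $U$ of an $\RCD(K,N)$ space, $N<\infty$. If $x_0\in\partial F\cap\partial E\cap U$, then $F=E$ in a neighborhood of $x_0$.}
\end{quote}
Theorem~\ref{thm:barrier} is a version in which $F$ is replaced by any closed set that satisfies the Laplacian comparison. To our knowledge these results are new also for Ricci limit spaces and Alexandrov spaces. From them we obtain comparison, uniqueness and continuity for the Dirichlet problem (Theorem~\ref{thm:comparison} and Corollary~\ref{cor:SWZ}). The only hypothesis on the domain excludes closed minimal hypersurfaces, which are an obstruction on smooth surfaces as well. For $K\ge0$ we show that the modulus of continuity of a solution is attained at the boundary. In the weighted Euclidean setting, the regularity assumptions of~\cite{JMN,Zu} are replaced in all dimensions by the one-sided condition that the weight be semiconcave (Corollary~\ref{cor:weights}).

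Simon's proof uses the smoothness of a minimizer outside a small closed set, tangent cones, and the Harnack inequality of Bombieri and Giusti~\cite{BG}. In our setting no smooth part is available, and tangent spaces need not be cones. Ding~\cite{Di} proved Sobolev inequalities for minimal graphs over non-collapsed manifolds with a lower Ricci bound, but we need one for arbitrary minimizers. Our primary tool is a non-smooth form of Reilly's formula~\cite{Re}, applied on both sides of $\Sigma=\partial E$ at once. If everything is smooth and compact, $\sigma$ is the surface measure of the minimal hypersurface $\Sigma$, and $-\Delta u=\psi\sigma$, then the second fundamental form cancels and
\[
 \int_{X\setminus\Sigma}\bigl(|\Hess u|^2+\Ric(\nabla u,\nabla u)\bigr)\,d\mu
 =2\int_\Sigma\ip{\nabla^\Sigma\psi}{\nabla^\Sigma u}\,d\sigma .
\]
That the second fundamental form enters with opposite signs on the two sides is the observation behind the eigenvalue estimate of Choi and Wang~\cite{CW}. We use the formula to extend functions from $\Sigma$ to $X$.

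The extension serves two purposes. It gives a Faber--Krahn inequality on $\Sigma$, and De Giorgi's iteration then shows that the contact set $Z=\partial F\cap\Sigma$ has positive perimeter measure near each of its points. In a smooth manifold, Hopf's maximum principle would now apply at regular points. Instead, we extend the function $\chi_Z$, which has zero tangential energy, to a function $u$ with $|\nabla u|\in L^4$. The map equal to $e^{i\pi u}$ on one side of $\Sigma$ and to $e^{-i\pi u}$ on the other is a Sobolev map into the circle. By Bochner's inequality it has a local Sobolev argument, and this forces $\chi_Z$ to be locally constant.

\section{Notation and definitions in the RCD setting}\label{sec:notation}

Throughout, $(X,d,\mu)$ is an $\RCD(K,N)$ space with $N<\infty$, and $\mu$ has full support. We fix $\kappa\ge\max\{-K,0\}$ and, increasing $N$ if necessary, assume that $N>2$. The space is proper and geodesic. On bounded sets we have the doubling estimate $\mu(B(x,R))\le C(R/r)^N\mu(B(x,r))$ for $r\le R$, a $1$-Poincar\'e inequality, the embedding $W^{1,2}\subset L^{2N/(N-2)}$, and the compact embedding $W^{1,2}\subset L^2$. Compactly supported Lipschitz functions are dense in $W^{1,2}(X)$, and Sobolev functions with bounded gradient are locally Lipschitz. The total variation measure $\|Dv\|$ is lower semicontinuous under $L^1_\loc$-convergence and equals $|\nabla v|\mu$ for $v\in W^{1,2}_\loc$. We write $P(E,\cdot)=\|D\chi_E\|$, and $\bDelta$ denotes the measure-valued Laplacian. For these facts, and the calculus used below, see~\cite{Gi,GH,GP}.

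The heat semigroup $P_t$ satisfies
\begin{equation}\label{eq:BE}
 |\nabla P_tv|\le e^{\kappa t}P_t|\nabla v|,\qquad
 \Lip(P_tv)\le Ct^{-1/2}\|v\|_\infty\qquad(0<t\le1).
\end{equation}
The first estimate holds also for $v\in\BV(X)\cap L^\infty(X)$, with the measure $\|Dv\|$ on the right~\cite{Sa,GH}. By~\cite{JLZ}, the heat kernel has two-sided Gaussian bounds for $t\le1$, and its gradient has a Gaussian upper bound. It is also proved there that for large $a>0$ the local Riesz transform $\nabla(a-\Delta)^{-1/2}$ is bounded on $L^p$, $1<p<\infty$.

A \emph{test function} is a bounded Lipschitz function $u\in D(\Delta)$ with $\Delta u\in W^{1,2}(X)$. For a compact subset of an open set there is a \emph{good cut-off function}, that is, a test function with bounded Laplacian and values in $[0,1]$ which equals $1$ on the compact set and has compact support in the open set. Every $u\in D(\Delta)$ has a Hessian in $L^2$, which is a local operator and obeys the Leibniz rule. For test functions $u,v$,
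\begin{equation}\label{eq:product}
 \nabla\ip{\nabla u}{\nabla v}=\Hess u(\nabla v,\cdot)+\Hess v(\nabla u,\cdot),
 \qquad \bigl|\nabla|\nabla u|\bigr|\le|\Hess u|,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm. Bochner's inequality~\cite[Section~3.3]{Gi} says that for $u\in D(\Delta)$ and $0\le\phi\in\Lip_c(X)$,
\begin{equation}\label{eq:Bochner}
 \int\bigl(\phi|\Hess u|^2+\Hess u(\nabla u,\nabla\phi)\bigr)d\mu
 \le\int\bigl(\Delta u\,\Div(\phi\nabla u)+\kappa\phi|\nabla u|^2\bigr)d\mu .
\end{equation}

\begin{defn}
Let $U\subset X$ be open. A function $u\in\BV_\loc(U)$ is of \emph{least gradient} in $U$ if $\|Du\|(V)\le\|Dv\|(V)$ for every open $V\Subset U$ and every $v\in\BV_\loc(U)$ such that $u-v$ has compact support in $V$. A set $E$ is \emph{minimizing} in $U$ if $\chi_E$ is of least gradient in $U$.
\end{defn}

Superlevel sets of functions of least gradient are minimizing, and uniform limits of such functions are of least gradient~\cite{HKLS}. We always replace a minimizing set $E$ by the open set of those points of $U$ that have a neighborhood essentially contained in $E$. By~\cite{KKLS} this changes $E\cap U$ by a null set. We write
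\[
 \Sigma=\partial E\cap U,\qquad D=U\setminus\overline E,\qquad \sigma=P(E,\cdot).
\]
Then $\mu(\Sigma)=0$, the support of $\sigma$ in $U$ is $\Sigma$, and $D$ is minimizing as well. We need three known properties of minimizing sets.

\begin{thm}\label{thm:known}
Let $E$ be minimizing in $U$.
\begin{enumerate}
\item[(a)] \textup{(\cite{KKLS})} For $x$ in a compact subset of $\Sigma$ and all small $r$, the ball $B=B(x,r)$ satisfies
\[
 \min\{\mu(B\cap E),\mu(B\cap D)\}\ge\frac{\mu(B)}{C},\qquad
 \frac{\mu(B)}{Cr}\le\sigma(B)\le\frac{C\mu(B)}{r}.
\]
\item[(b)] \textup{(\cite{BPS})} The set $E$ has density $1/2$ at $\sigma$-almost every point.
\item[(c)] \textup{(\cite{MS}, \cite[Theorem~5.2]{GMS})} If $V\subset X\setminus\overline E$ is open and every point of $V$ has a nearest point of $\overline E$ lying in $U$, then $\bDelta\dist(\cdot,E)\le\kappa\dist(\cdot,E)\,\mu$ in $V$.
\end{enumerate}
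\end{thm}

\begin{defn}\label{def:barrier}
A closed set $A\subset X$ is a \emph{barrier for $E$ at $x_0\in\Sigma$} if $x_0\in A$, $A\cap D=\emptyset$, and the function $g=\dist(\cdot,A)$ satisfies $\bDelta g\le\Lambda g\,\mu$ in $D\cap B(x_0,r)$ for some $\Lambda\ge0$ and $r>0$.
\end{defn}

If $F\subset E$ is minimizing in $U$ and $x_0\in\partial F\cap\Sigma$, then $\overline F$ is a barrier by Theorem~\ref{thm:known}(c).

\section{Preliminary results related to minimal boundaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:SMP}, $E$ is minimizing in $U$, $x_0\in\Sigma$, and $B_r=B(x_0,r)$. After multiplying the metric by a large constant, we assume that $B_{30}\Subset U$ and that Theorem~\ref{thm:known}(a) holds for $x\in\Sigma\cap B_{20}$ and $r\le3$. If a barrier is given, we also assume that $\bDelta g\le\kappa g\mu$ in $D\cap B_{10}$, increasing $\kappa$ if necessary. Constants $C$ may depend on these fixed data. Dependence on further parameters is shown by a subscript.

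Let $\rho=\dist(\cdot,\Sigma)$ and $\nu=\nabla\rho$, so that $|\nu|=1$ almost everywhere in $U$. Theorem~\ref{thm:known}, applied to $E$ and to $D$, and a covering argument give
\begin{equation}\label{eq:rho}
 \bDelta\rho\le\kappa\rho\,\mu\ \text{ in }B_{10}\setminus\Sigma,\qquad
 \mu(B_{10}\cap\{\rho\le t\})\le Ct\quad(t>0).
\end{equation}
We will work in thin layers next to $\Sigma$. Fix a smooth non-decreasing function $h$ with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$, and set
\[
 h_\eps=h(\rho/\eps),\qquad \omega_\eps=\eps^{-1}h'(\rho/\eps),\qquad
 \nt v=\nabla v-\ip{\nabla v}{\nu}\nu .
\]
Thus $\nabla h_\eps=\omega_\eps\nu$ and $\nt\omega_\eps=0$. The \emph{tangential energy} of a Lipschitz function $f$ is
\[
 \Ecal(f)=\limsup_{\eps\to0}\int_{D\cap B_3}|\nt f|^2\omega_\eps\,d\mu .
\]

\begin{lem}\label{lem:layers}
Let $S=D$ or $S=E$.
\begin{enumerate}
\item[(a)] For $\phi\in C_c(B_{10})$ we have $\int_S\phi\,\omega_\eps\,d\mu\to\int\phi\,d\sigma$ as $\eps\to0$.
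\item[(b)] If $0\le\phi\in W^{1,2}_\loc(S)$ is bounded and vanishes outside $B_9$, then
\begin{gather}
 \limsup_{\eps\to0}\int_S\phi\,\omega_\eps\,d\mu\le\int_S|\nabla\phi|\,d\mu,\label{eq:sharp-trace}\\
 \sup_{0<\eps<1}\int_S\phi\,\omega_\eps\,d\mu\le C\int_S(|\nabla\phi|+\phi)\,d\mu.\label{eq:layer-trace}
\end{gather}
\end{enumerate}
\end{lem}

By monotone convergence, \eqref{eq:layer-trace} extends to unbounded $\phi$ whose truncations are as in (b).

\begin{proof}
By symmetry we may take $S=D$.

(a) For $0\le\phi\in\Lip_c(B_{10})$,
\[
 \int_D\phi\,\omega_\eps\,d\mu=-\int_Dh_\eps\ip{\nabla\phi}{\nu}\,d\mu-\int_Dh_\eps\phi\,d\bDelta\rho .
\]
By~\eqref{eq:rho}, the left side is bounded and $\bDelta\rho$ is bounded above. Hence $\int_D\phi\,d|\bDelta\rho|<\infty$, and $\chi_D\omega_\eps\mu$ converges weakly in $B_{10}$ to a measure $\sigma'$ on $\Sigma$ with
\begin{equation}\label{eq:sigma-prime}
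 \int\phi\,d\sigma'=-\int_D\ip{\nabla\phi}{\nu}\,d\mu-\int_D\phi\,d\bDelta\rho .
\end{equation}
Since $\chi_Dh_\eps\to\chi_D$, lower semicontinuity gives $\sigma\le\sigma'$.

For the converse, let $E_0=E\cap B_R$, where $R\in(11,12)$ is chosen so that $E_0$ has finite perimeter. By Theorem~\ref{thm:known}(a) and the Gaussian lower bound, there is $c\in(0,1)$ with $P_t\chi_{E_0}\ge c$ on $\Sigma\cap B_{10}$ for $t\le1$. Write
\[
 P_t\chi_{E_0}=cf_t+(P_t\chi_{E_0}-c)_+,\qquad f_t=\min\{1,P_t\chi_{E_0}/c\}.
\]
The lengths of the gradients of the two summands add up. As $t\to0$, \eqref{eq:BE} gives $\limsup\int\phi|\nabla P_t\chi_{E_0}|\,d\mu\le\int\phi\,d\sigma$, while by lower semicontinuity the second summand contributes at least $(1-c)\int\phi\,d\sigma$. Therefore $\limsup\int\phi|\nabla f_t|\,d\mu\le\int\phi\,d\sigma$. Now $f_t=1$ on $\Sigma\cap B_{10}$ and $f_t\to0$ at every point of $D$. Using $\phi f_t$ in~\eqref{eq:sigma-prime} and letting $t\to0$, we obtain $\int\phi\,d\sigma'\le\int\phi\,d\sigma$.

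(b) We may assume that $\phi\le1$ and $|\nabla\phi|\in L^1(D)$. Choose $V=B_R$ with $9<R<10$ and $\sigma(\partial V)=0$. The functions $1-\chi_Dh_\eps(1-\phi)$ converge to $\chi_E+\phi\chi_D$, which is a competitor for $\chi_E$ in $V$. Hence
\[
 \sigma(V)\le\liminf_{\eps\to0}\int_{D\cap V}\bigl((1-\phi)\omega_\eps+|\nabla\phi|\bigr)d\mu ,
\]
and~\eqref{eq:sharp-trace} follows from (a). For $\tau<\eps$, testing~\eqref{eq:rho} with $\chi_D(h_\tau-h_\eps)\phi\ge0$ gives
\[
 \int_D\phi\,\omega_\eps\,d\mu\le\int_D\phi\,\omega_\tau\,d\mu+\int_D(|\nabla\phi|+\kappa\rho\phi)\,d\mu .
\]
Letting $\tau\to0$ yields~\eqref{eq:layer-trace}.
\end{proof}

\begin{lem}\label{lem:trace}
Restriction of Lipschitz functions to $\Sigma$ extends to a bounded linear operator $T\colon W^{1,2}(X)\to L^q(B_8,\sigma)$, where $q=2(N-1)/(N-2)$. It has the following properties.
\begin{enumerate}
\item[(a)] If $v_\eps\to v$ weakly in $W^{1,2}(X)$ along a sequence $\eps\to0$, then $Tv_\eps\to Tv$ in $L^2(B_8,\sigma)$, and
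\[
 \int_S\phi\,v_\eps^m\,\omega_\eps\,d\mu\to\int\phi\,(Tv)^m\,d\sigma
 \qquad\bigl(\phi\in C_c(B_8),\ m=1,2,\ S=D,E\bigr).
\]
In particular, $Tv$ is determined locally by the values of $v$ on either side of $\Sigma$.
\item[(b)] If $\Psi\colon\R\to\R$ is Lipschitz and $\Psi(0)=0$, then $T(\Psi\circ v)=\Psi\circ Tv$.
\item[(c)] If $v$ is bounded, has compact support in $B_8$, and $Tv=0$, then $\chi_Dv\in W^{1,2}(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi\in\Lip_c(B_9)$ equal $1$ on $B_8$. For Lipschitz $v$, apply Lemma~\ref{lem:layers} to $|\xi v|^q$. Since $2(q-1)=2N/(N-2)$, the H\"older and Sobolev inequalities give $\|v\|_{L^q(B_8,\sigma)}\le C\|v\|_{W^{1,2}}$, which defines $T$. The same lemma applied to $(\xi v)^2$ gives
\[
 \int_{B_8}(Tv)^2\,d\sigma+\sup_\eps\int_{B_8}v^2\omega_\eps\,d\mu\le C\|v\|_{L^2(B_9)}\|v\|_{W^{1,2}}
\]
for Lipschitz $v$, and then for all $v\in W^{1,2}(X)$. In (a) we have $v_\eps\to v$ in $L^2(B_9)$. The last estimate therefore allows us to replace $v_\eps$ by $v$, and $v$ by a Lipschitz function, for which the claim is Lemma~\ref{lem:layers}(a). Part (b) follows from (a) by Lipschitz approximation.

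In (c), part (a) gives $\int|v|\omega_\eps\,d\mu\to0$. As $\chi_Dh_\eps v\to\chi_Dv$, we get $\|D(\chi_Dv)\|\le|\nabla v|\mu$. By~\eqref{eq:BE}, $P_t(\chi_Dv)$ stays bounded in $W^{1,2}(X)$ as $t\to0$, and the claim follows.
\end{proof}

The next lemma is a Caccioppoli inequality for the distance from a barrier. It takes the place of the Jacobi equation. The idea of comparing a minimizer with level sets of a distance function is taken from~\cite{CC,MS}.

\begin{lem}\label{lem:Cacc}
Let $A$ be a barrier at $x_0$, let $g=\dist(\cdot,A)$, and let $\lambda=\kappa g\mu-\bDelta g\ge0$ in $D\cap B_{10}$. If $\theta\ge0$ is Lipschitz and vanishes outside $B_9$, then
\[
 \limsup_{\eps\to0}\int_D(\theta-g)_+|\nt g|^2\omega_\eps\,d\mu+2\int_D(\theta-g)_+\,d\lambda
 \le\int_{D\cap\{g<\theta\}}(|\nabla\theta|^2+\kappa\theta^2)\,d\mu .
\]
\end{lem}

\begin{proof}
Set $\phi=(\theta-g)_+$. Integrating $\chi_Dh_\eps\phi$ against $\lambda$, we find that
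\[
 \int_D\phi\bigl(1-\ip{\nabla g}{\nu}\bigr)\omega_\eps\,d\mu+\int_Dh_\eps\phi\,d\lambda
 =\int_D\phi\,\omega_\eps\,d\mu+\int_Dh_\eps\bigl(\ip{\nabla\phi}{\nabla g}+\kappa g\phi\bigr)d\mu .
\]
Since $|\nabla g|=1$ almost everywhere in $D$, we have $|\nt g|^2=1-\ip{\nabla g}{\nu}^2\le2(1-\ip{\nabla g}{\nu})$. By~\eqref{eq:sharp-trace}, the limit of the right side is at most $\int_D(|\nabla\phi|+\ip{\nabla\phi}{\nabla g}+\kappa g\phi)\,d\mu$. This integrand vanishes almost everywhere outside $\{g<\theta\}$. On that set $2g\phi\le\theta^2$ and
\[
 2|\nabla\phi|+2\ip{\nabla\phi}{\nabla g}\le1+|\nabla\phi|^2+2\ip{\nabla\phi}{\nabla g}=|\nabla\theta|^2.\qedhere
\]
\end{proof}

Take $A=\overline\Sigma$ and $\theta=3\eps\xi$, where $\xi$ is a cut-off function equal to $1$ on $B_8$. Then Lemma~\ref{lem:Cacc} and~\eqref{eq:rho} give
\begin{equation}\label{eq:small-H}
 |\bDelta\rho|\bigl(D\cap B_8\cap\{\rho\le2\eps\}\bigr)\le C\eps^2 .
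\end{equation}
This will control the error in the following integration by parts along the level sets of $\rho$.

\begin{lem}\label{lem:parts}
If $u$ is a test function and $\phi\in\Lip_c(D\cap B_8)$, then
\[
 \biggl|\int\phi\bigl(\Delta u-\Hess u(\nu,\nu)\bigr)d\mu+\int\ip{\nt\phi}{\nt u}\,d\mu\biggr|
 \le\Lip(u)\int|\phi|\,d|\bDelta\rho| .
\]
\end{lem}

\begin{proof}
Let $\xi$ be a good cut-off function supported in $D\cap B_8$ and equal to $1$ near the support of $\phi$. Then $\bDelta(\xi\rho)$ is a finite measure. For $v=P_t(\xi\rho)$, formula~\eqref{eq:product} gives
\[
 \Hess u(\nabla v,\nabla v)=\bigl\langle\nabla v,\nabla\ip{\nabla u}{\nabla v}\bigr\rangle-\tfrac12\bigl\langle\nabla u,\nabla|\nabla v|^2\bigr\rangle ,
\]
and so
\begin{multline*}
 \int\bigl(\phi\Hess u(\nabla v,\nabla v)+\ip{\nabla u}{\nabla v}\ip{\nabla\phi}{\nabla v}\bigr)d\mu\\
 =-\int\phi\ip{\nabla u}{\nabla v}\Delta v\,d\mu+\frac12\int|\nabla v|^2\Div(\phi\nabla u)\,d\mu .
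\end{multline*}
Let $t\to0$. On the support of $\phi$ we have $\nabla v\to\nu$ in $L^2$, and $|\nabla v|\le1+o(1)$ uniformly by~\eqref{eq:BE} and the Gaussian bound. The last integral therefore tends to $\int\Div(\phi\nabla u)\,d\mu=0$. Moreover,
\[
 \int|\phi||\Delta v|\,d\mu\le\int P_t|\phi|\,d|\bDelta(\xi\rho)|\to\int|\phi|\,d|\bDelta\rho| .
\]
Subtracting the resulting estimate from $\int(\phi\Delta u+\ip{\nabla\phi}{\nabla u})\,d\mu=0$ proves the lemma.
\end{proof}

\section{Extension of functions from a minimal boundary}

We extend a function $f$ from $\Sigma$ approximately, by solving a Robin problem with a parameter $\delta$. The Robin condition gives a favorable sign to the right side of Reilly's formula. Let
\[
 \xi=\min\{1,(5-d(x_0,\cdot))_+\},\qquad \eta=\min\{1,(3-d(x_0,\cdot))_+\}.
\]

\begin{prop}\label{pro:Robin}
Let $f\colon X\to[0,1]$ be Lipschitz and let $\delta>0$. There is $u\in W^{1,2}(X)$ with $0\le u\le1$ such that, with $\psi=(f-Tu)/\delta$,
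\begin{gather}
 \int\bigl(\ip{\nabla u}{\nabla\phi}+u\phi\bigr)d\mu=\int\xi\psi\,T\phi\,d\sigma\quad\text{for all }\phi\in W^{1,2}(X),\label{eq:Robin}\\
 \|u\|_{W^{1,2}}^2+\delta\int\xi\psi^2\,d\sigma\le\frac1\delta\int\xi f^2\,d\sigma,\label{eq:Robin-energy}\\
 \int\eta^4\psi^2\,d\sigma+\int\eta^8|\nabla u|^4\,d\mu\le CQ,\label{eq:Robin-gain}
\end{gather}
where $C$ is independent of $f$ and $\delta$, and
\[
 Q=\frac{\Ecal(f)}{\delta}+\int\eta^2(u^2+|\nabla u|^2)\,d\mu+\delta\int\eta^2\psi^2\,d\sigma .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the problem in a layer.} Let $u_\eps$ minimize
\[
 \|v\|_{W^{1,2}}^2+\frac1\delta\int_D\xi(f-v)^2\omega_\eps\,d\mu
\]
over $v\in W^{1,2}(X)$. By truncation, $0\le u_\eps\le1$. The Euler--Lagrange equation is
\[
 \Delta u_\eps=u_\eps-b,\qquad b=\chi_D\,\xi\,\omega_\eps\psi_\eps,\qquad\psi_\eps=(f-u_\eps)/\delta .
\]
Thus $\|\Delta u_\eps\|_\infty\le C_\delta/\eps$. From $u_\eps=P_\eps u_\eps-\int_0^\eps P_t\Delta u_\eps\,dt$ and~\eqref{eq:BE} we get
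\begin{equation}\label{eq:Lip-eps}
 \Lip(u_\eps)\le C_\delta\,\eps^{-1/2}.
\end{equation}
In particular, $b$ is Lipschitz and $u_\eps$ is a test function.

Comparison with $v=0$ shows that $u_\eps$ is bounded in $W^{1,2}(X)$. Let $u$ be a weak limit along a sequence $\eps\to0$. Lemma~\ref{lem:trace}(a) gives~\eqref{eq:Robin-energy}, and~\eqref{eq:Robin} first for Lipschitz $\phi$ and then by density. It also gives
\[
 \|u_\eps\|_{W^{1,2}}^2=\int bu_\eps\,d\mu\to\int\xi\psi\,Tu\,d\sigma=\|u\|_{W^{1,2}}^2,
\]
so $u_\eps\to u$ strongly in $W^{1,2}(X)$.

\emph{Step 2: Reilly's formula.} In this step we write $u,\psi$ for $u_\eps,\psi_\eps$. Let $\zeta=\eta^2$ and $\phi=\zeta^2$, and note that $\xi=1$ on the support of $\zeta$. We remove the large normal part of the Hessian by setting
\[
 R=\Hess u+b\,\nu\otimes\nu,\qquad\text{so that}\qquad |R|^2=|\Hess u|^2+2b\Hess u(\nu,\nu)+b^2.
\]
Since $\int u\Div(\phi\nabla u)\,d\mu\le0$, inequality~\eqref{eq:Bochner} gives
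\[
 \int\bigl(\phi|\Hess u|^2+\Hess u(\nabla u,\nabla\phi)\bigr)d\mu
 \le\int\bigl(-\phi b\Delta u-b\ip{\nabla\phi}{\nabla u}+\kappa\phi|\nabla u|^2\bigr)d\mu .
\]
Using $b^2=bu-b\Delta u$, we rewrite this as
\begin{multline*}
 \int\bigl(\phi|R|^2+R(\nabla u,\nabla\phi)\bigr)d\mu
 \le-2\int\phi b\bigl(\Delta u-\Hess u(\nu,\nu)\bigr)d\mu\\
 +\int\bigl(-b\ip{\nt\phi}{\nt u}+\phi bu+\kappa\phi|\nabla u|^2\bigr)d\mu .
\end{multline*}
Apply Lemma~\ref{lem:parts} to the function $\phi b$. By~\eqref{eq:small-H} and~\eqref{eq:Lip-eps}, the error is at most $C_\delta\,\eps^{-1/2}\eps^{-1}\eps^2=C_\delta\,\eps^{1/2}$. As $\nt\omega_\eps=0$, we obtain
\begin{multline}\label{eq:Reilly}
 \int\bigl(\phi|R|^2+R(\nabla u,\nabla\phi)\bigr)d\mu
 \le\int_D\bigl(2\phi\ip{\nt\psi}{\nt u}+\psi\ip{\nt\phi}{\nt u}\bigr)\omega_\eps\,d\mu\\
 +\int\bigl(\phi bu+\kappa\phi|\nabla u|^2\bigr)d\mu+C_\delta\,\eps^{1/2}.
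\end{multline}
Young's inequality gives
\begin{align*}
 2\phi\ip{\nt\psi}{\nt u}&\le\delta^{-1}\zeta^2\bigl(|\nt f|^2-|\nt u|^2\bigr),\\
 \psi\ip{\nt\phi}{\nt u}&\le\delta^{-1}\zeta^2|\nt u|^2+\delta\psi^2|\nabla\zeta|^2,\\
 |R(\nabla u,\nabla\phi)|&\le\tfrac12\zeta^2|R|^2+2|\nabla\zeta|^2|\nabla u|^2 .
\end{align*}
The terms containing $|\nt u|^2$ cancel. We have $|\nabla\zeta|\le2\eta$, and the equation for $u$, tested with $\phi u$, gives $\int\phi bu\,d\mu\le C\int\eta^2(u^2+|\nabla u|^2)\,d\mu$. Hence~\eqref{eq:Reilly}, Step~1 and Lemma~\ref{lem:trace}(a) imply that
\[
 \limsup_{\eps\to0}\int\zeta^2|R|^2\,d\mu\le CQ .
\]

\emph{Step 3: proof of~\eqref{eq:Robin-gain}.} Now $u,\psi$ denote the limits again. Set $v=\zeta|\nabla u|$. On a compact subset of $U\setminus\Sigma$ we have $R=\Hess u_\eps$ for small $\eps$. By~\eqref{eq:product} and lower semicontinuity, $v\in W^{1,2}_\loc(U\setminus\Sigma)$ and
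\begin{equation}\label{eq:v}
 \int_{U\setminus\Sigma}(|\nabla v|^2+v^2)\,d\mu\le CQ .
\end{equation}
For $\phi\in\Lip_c(B_4)$, test~\eqref{eq:Robin} with $\zeta\phi(1-h_\tau)$ and let $\tau\to0$. Using Lemma~\ref{lem:layers} on both sides of $\Sigma$, with~\eqref{eq:layer-trace} applied to $v^2$, we get
\[
 \biggl|\int\zeta\psi\phi\,d\sigma\biggr|\le\limsup_{\tau\to0}\int|\phi|\,v\,\omega_\tau\,d\mu
 \le C\|\phi\|_{L^2(\sigma)}\,Q^{1/2}.
\]
This bounds the first term of~\eqref{eq:Robin-gain}.

For the second term, let $v_M=\min\{v,M\}$ and test~\eqref{eq:Robin} with the non-negative function $u\zeta^2v_M^2h_\tau$, whose trace is zero. Since $0\le u\le1$,
\[
 \int h_\tau v^2v_M^2\,d\mu\le\int_{U\setminus\Sigma}\bigl(2vv_M|\nabla v|+4vv_M^2+vv_M^2\,\omega_\tau\bigr)d\mu .
\]
Apply~\eqref{eq:layer-trace} to $vv_M^2$, noting that $|\nabla(vv_M^2)|\le3vv_M|\nabla v|$, and let $\tau\to0$. With~\eqref{eq:v} this gives
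\[
 \int v^2v_M^2\,d\mu\le C\int_{U\setminus\Sigma}vv_M(|\nabla v|+v)\,d\mu
 \le C\biggl(\int v^2v_M^2\,d\mu\biggr)^{1/2}Q^{1/2}.
\]
The left side is finite, and letting $M\to\infty$ we conclude that $\int v^4\,d\mu\le CQ$.
\end{proof}

The first consequence is a Faber--Krahn inequality on $\Sigma$.

\begin{cor}\label{cor:FK}
Let $\gamma=1/(2N-2)$. If $f\colon X\to[0,1]$ is Lipschitz and vanishes outside $B_2$, then
\[
 \int f^2\,d\sigma\le C\,\sigma(\{f>0\})^\gamma\biggl(\Ecal(f)+\int f^2\,d\sigma\biggr).
\]
\end{cor}

\begin{proof}
Let $m=\sigma(\{f>0\})$, which we may assume positive, and let $L=\Ecal(f)+\int f^2\,d\sigma$. In Proposition~\ref{pro:Robin} we have $\|u\|_{W^{1,2}}^2\le L/\delta$ and $Q\le L/\delta$ by~\eqref{eq:Robin-energy}. The exponent $q$ of Lemma~\ref{lem:trace} satisfies $1-2/q=2\gamma$. Since $f=Tu+\delta\psi$,
\[
 \int f^2\,d\sigma\le2m^{2\gamma}\|Tu\|_{L^q(B_2,\sigma)}^2+2\delta^2\int_{B_2}\psi^2\,d\sigma
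 \le C\bigl(m^{2\gamma}/\delta+\delta\bigr)L .
\]
Choose $\delta=m^\gamma$.
\end{proof}

The second is an exact extension of functions with zero tangential energy.

\begin{cor}\label{cor:zero-energy}
Let $f_j\colon X\to[0,1]$ be Lipschitz, with $\Ecal(f_j)\to0$ and $f_j\to f$ in $L^2(B_2,\sigma)$. Then there is $u\in W^{1,2}(X)$ with $0\le u\le1$, $|\nabla u|\in L^4(X)$ and $Tu=f$ on $\Sigma\cap B_{3/2}$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{pro:Robin} to $f_j$ with $\delta_j=\Ecal(f_j)+1/j$, obtaining $u_j$, $\psi_j$ and $Q_j$. Testing~\eqref{eq:Robin} with $\eta^2u_j$ gives
\[
 \int\eta^2(u_j^2+|\nabla u_j|^2)\,d\mu\le C+2\int\eta^2|\psi_j|\,d\sigma .
\]
Also $\delta_j\psi_j^2\le|\psi_j|$. By~\eqref{eq:Robin-gain},
\[
 Q_j\le C+3\int\eta^2|\psi_j|\,d\sigma\le C+CQ_j^{1/2},
\]
so $Q_j\le C$. Hence $|\nabla u_j|$ is bounded in $L^4(B_2)$ and $\|Tu_j-f_j\|_{L^2(B_2,\sigma)}\le C\delta_j\to0$. Multiply $u_j$ by a cut-off function supported in $B_2$ and equal to $1$ on $B_{3/2}$. By Lemma~\ref{lem:trace}(a), any weak limit of the products has the required properties.
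\end{proof}

\section{The strong maximum principle}\label{sec:SMP}

We first show that a barrier cannot touch $\Sigma$ along a null set.

\begin{prop}\label{pro:positive}
If $A$ is a barrier for $E$ at $x_0$, then $\sigma(A\cap B_r)>0$ for every $r>0$.
\end{prop}

\begin{proof}
The rescaling in Section~\ref{sec:prelim} may be as large as we wish, so it suffices to treat $r=1$. Suppose that $\sigma(A\cap B_1)=0$. For $0<k\le1$ let
\[
 w=1-d(x_0,\cdot)-g/k,\qquad m(s)=\sigma(\{w>s\}).
\]
The function $w$ is $2/k$-Lipschitz, and $m(0)\le\sigma(B_1\cap\{g<k\})\to0$ as $k\to0$. All constants below are independent of $k$.

Let $0\le s<t\le1/2$ and $\tau=(t-s)/4$. We claim that
\begin{equation}\label{eq:cover}
 \mu(D\cap\{w>s+2\tau\})\le Ck\,\tau^{1-N}m(s).
\end{equation}
Indeed, a point $x$ of this set has $g(x)<k$. A shortest path from $x$ to $A$ meets $\Sigma$ at a point $y$ with $g(y)=g(x)-d(x,y)$. Thus $d(x,y)<k$, and $w(y)\ge w(x)$ because $k\le1$. Let $\{y_i\}$ be a maximal $2k$-separated subset of $\Sigma\cap\{w>s+2\tau\}$. The balls $B(y_i,3k)$ cover the set in~\eqref{eq:cover}, while the balls $B(y_i,k\tau)$ are disjoint and lie in $\{w>s\}$. By doubling and Theorem~\ref{thm:known}(a),
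\[
 \mu(B(y_i,3k))\le C\tau^{-N}\mu(B(y_i,k\tau))\le Ck\,\tau^{1-N}\sigma(B(y_i,k\tau)),
\]
and~\eqref{eq:cover} follows by summation.

Apply Lemma~\ref{lem:Cacc} with $\theta=k(1-d(x_0,\cdot)-s-2\tau)_+$. Here $(\theta-g)_+=k(w-s-2\tau)_+$, and both $\theta$ and $|\nabla\theta|$ are at most $k$. Together with~\eqref{eq:cover}, this yields
\[
 \limsup_{\eps\to0}\int_{D\cap\{w>s+3\tau\}}k^{-2}|\nt g|^2\omega_\eps\,d\mu\le C\tau^{-N}m(s).
\]
By Lemma~\ref{lem:layers}(a) we also have $\limsup_{\eps}\int_{D\cap\{w\ge s+3\tau\}}\omega_\eps\,d\mu\le m(s)$. The function $f=\min\{1,(w-s-3\tau)_+/\tau\}$ therefore satisfies $\Ecal(f)\le C\tau^{-N-2}m(s)$. It equals $1$ on $\{w>t\}$ and vanishes outside $\{w>s\}\subset B_1$. By Corollary~\ref{cor:FK},
\[
 m(t)\le C(t-s)^{-N-2}m(s)^{1+\gamma}.
\]
For $s_j=(1-2^{-j})/2$, induction gives $m(s_j)\le2^{-j(N+2)/\gamma}m(0)$ as soon as $m(0)$ is small enough. So $m(1/2)=0$ for small $k$. This is impossible, since $w(x_0)=1$ and $x_0$ is in the support of $\sigma$.
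\end{proof}

It follows that each side of a minimal boundary is locally connected at the boundary.

\begin{lem}\label{lem:connected}
For $0<r\le1$ there is $r'\in(0,r)$ such that $E\cap B_{r'}$ lies in a single component of $E\cap B_r$. The same holds for $D$.
\end{lem}

\begin{proof}
Let $E_1$ be a component of $E\cap B_r$ and $E_1'=(E\cap B_r)\setminus E_1$. Both sets are open, and their boundaries in $B_r$ lie in $\Sigma$. Approximating their characteristic functions by $\chi_{E_1}h_\eps$ and $\chi_{E_1'}h_\eps$, we see from Lemma~\ref{lem:layers}(a) that $P(E_1,\cdot)+P(E_1',\cdot)\le\sigma$ in $B_r$. If $v$ is a competitor for $\chi_{E_1}$ in $V\Subset B_r$, then $v+\chi_{E_1'}$ is a competitor for $\chi_E$, whence
\[
 P(E_1,V)+P(E_1',V)\le\sigma(V)\le\|Dv\|(V)+P(E_1',V).
\]
Thus every component is minimizing in $B_r$.

A component that meets the connected set $B_{r/4}$ has a boundary point there. The constants in Theorem~\ref{thm:known}(a) are uniform over sets minimizing in $B_r$, so such a component has measure bounded from below, and there are finitely many of them. Choose $r'$ so that every component meeting $B_{r'}$ has $x_0$ in its boundary.

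Suppose that there are two such components, $E_1$ and $E_2$. Then $\overline{E_2}$ is a barrier at $x_0$ for the minimizing set $B_r\setminus\overline{E_1}$. By Proposition~\ref{pro:positive}, the set $Y=\partial E_1\cap\partial E_2\cap B_r$ satisfies $P(E_1,Y)>0$. By Theorem~\ref{thm:known}(a), the measures $P(E_1,\cdot)$ and $P(E_2,\cdot)$ are comparable on small balls centered in $Y$, and hence have the same null subsets of $Y$. By Theorem~\ref{thm:known}(b), there is a point of $Y\subset\Sigma$ at which both $E_1$ and $E_2$ have density $1/2$. There $D$ has density zero, contrary to Theorem~\ref{thm:known}(a).
\end{proof}

The last tool is a local lifting theorem for maps into $\Sph^1\subset\mathbb C$; for the Euclidean theory see~\cite{BBM}. It does not involve $E$, and here the constants may depend on the map.

\begin{lem}\label{lem:lift}
Let $\Theta\colon B_{3/2}\to\Sph^1$ belong to $W^{1,2}_\loc$, with $|\nabla\Theta|\in L^4(B_{3/2})$. Then $\Theta=e^{i\theta}$ in $B_r$ for some $r\in(0,1)$ and some real $\theta\in W^{1,2}(B_r)$.
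\end{lem}

\begin{proof}
We will find a real $p\in W^{1,2}(X)$ such that $\Phi=\Theta e^{ip}$ is Lipschitz near $x_0$. Then $\Phi$ has a Lipschitz argument in a small ball, and subtracting $p$ gives $\theta$.

Write $\Theta=\Theta_1+i\Theta_2$. Let $\alpha$ be the product of $\Theta_1\nabla\Theta_2-\Theta_2\nabla\Theta_1$ with a cut-off function supported in $B_{3/2}$ and equal to $1$ on $B_1$. Then $\alpha\in L^2\cap L^4$, and $\nabla\Theta=i\Theta\alpha$ in $B_1$. Fix $a$ so that $\mathcal R=\nabla(a-\Delta)^{-1/2}$ is bounded on $L^{4/3}$ and on $L^4$, and let $p_1\in W^{1,2}(X)$ be the weak solution of $(a-\Delta)p_1=\Div\alpha$. Then $\nabla p_1=-\mathcal R\mathcal R^*\alpha\in L^4$. Set
\[
 p=p_1+a\int_0^1P_tp_1\,dt,\qquad \beta=\alpha+\nabla p,\qquad z=aP_1p_1 .
\]
Then $\Div\beta=z$. By~\eqref{eq:BE} and the heat kernel bounds, $|\beta|\in L^4(X)$, and $z$ and $|\nabla z|$ are locally bounded. In $B_1$ we have
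\[
 \nabla\Phi=i\Phi\beta,\qquad \Delta\Phi=(iz-|\beta|^2)\Phi\in L^2(B_1).
\]

After multiplication by a good cut-off function, the real and imaginary parts $\Phi_1,\Phi_2$ are bounded elements of $D(\Delta)$ with gradients in $L^4$. The Leibniz rule for the Hessian extends to such functions by approximation with $P_t$. Applying it to $\Phi_1^2+\Phi_2^2=1$ gives $\sum_j\Phi_j\Hess\Phi_j=-\beta\otimes\beta$, and hence $\sum_j|\Hess\Phi_j|^2\ge|\beta|^4$. Let $0\le\phi\in\Lip_c(B_1)$ have bounded Laplacian. Adding the inequalities~\eqref{eq:Bochner} for $\Phi_1$ and $\Phi_2$, we get
\[
 \int\bigl(\phi|\beta|^4-\tfrac12|\beta|^2\Delta\phi\bigr)d\mu
 \le\int\bigl(\phi(z^2+|\beta|^4)+z\ip{\beta}{\nabla\phi}+\kappa\phi|\beta|^2\bigr)d\mu .
\]
The quartic terms cancel, and $\int(\phi z^2+z\ip{\beta}{\nabla\phi})\,d\mu=-\int\phi\ip{\beta}{\nabla z}\,d\mu$. Thus $G=1+|\beta|^2\in L^2(B_1)$ satisfies
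\begin{equation}\label{eq:subsol}
 \int G\,\Delta\phi\,d\mu\ge-C\int G\phi\,d\mu .
\end{equation}

Let $\zeta$ be a good cut-off function supported in $B_1$ and equal to $1$ on $B_{1/2}$. Let $f\ge0$ be bounded and supported in $B_{1/4}$, and put $I(t)=\int G\zeta P_tf\,d\mu$. By the Gaussian bounds, $P_tf+|\nabla P_tf|\le C\|f\|_{L^1}$ on $B_1\setminus B_{1/2}$ for $0<t\le1$. Using~\eqref{eq:subsol} with $\phi=\zeta P_tf$, we obtain
\[
 I'(t)=\int G\bigl(\Delta(\zeta P_tf)-2\ip{\nabla\zeta}{\nabla P_tf}-P_tf\,\Delta\zeta\bigr)d\mu\ge-CI(t)-C\|f\|_{L^1}.
\]
Hence $\int Gf\,d\mu=I(0)\le CI(1)+C\|f\|_{L^1}\le C\|f\|_{L^1}$. It follows that $|\nabla\Phi|=|\beta|$ is bounded in $B_{1/4}$, and so $\Phi$ is Lipschitz near $x_0$.
\end{proof}

\begin{thm}\label{thm:barrier}
Let $E$ be minimizing in an open subset $U$ of an $\RCD(K,N)$ space, and let $A$ be a barrier for $E$ at $x_0\in\partial E\cap U$. Then $\partial E\cap B(x_0,r)\subset A$ for some $r>0$.
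\end{thm}

\begin{proof}
Let $Z=A\cap\Sigma$. We first show that $\chi_Z$ has zero tangential energy. For $0<k\le1$, apply Lemma~\ref{lem:Cacc} with $\theta=2k\min\{1,(4-d(x_0,\cdot))_+\}$. Since $\rho\le g$ in $D\cap B_4$, the volume bound in~\eqref{eq:rho} gives
\[
 \limsup_{\eps\to0}\int_{D\cap B_3\cap\{g<k\}}|\nt g|^2\omega_\eps\,d\mu\le Ck^2 .
\]
Consequently each summand in
\[
 f_j=\frac1j\sum_{l=j+1}^{2j}\min\{1,(2-2^lg)_+\}
\]
has tangential energy at most $C$. The gradients of the summands are concentrated on disjoint sets, so $\Ecal(f_j)\le C/j$. Moreover, $f_j\to\chi_Z$ pointwise on $\Sigma$. Corollary~\ref{cor:zero-energy} provides $u\in W^{1,2}(X)$ with $|\nabla u|\in L^4$ and $Tu=\chi_Z$ on $\Sigma\cap B_{3/2}$.

By Lemma~\ref{lem:trace}(b), $\sin\pi u$ has zero trace in $B_{3/2}$. By Lemma~\ref{lem:trace}(c), the map
\[
 \Theta=\cos\pi u+i(1-2\chi_D)\sin\pi u=
 \begin{cases}e^{i\pi u}&\text{in }E,\\ e^{-i\pi u}&\text{in }D,\end{cases}
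\]
belongs to $W^{1,2}_\loc(B_{3/2})$. As $\mu(\Sigma)=0$, we have $|\nabla\Theta|=\pi|\nabla u|\in L^4$. By Lemma~\ref{lem:lift}, $\Theta=e^{i\theta}$ in some ball $B_r$, with $\theta\in W^{1,2}(B_r)$.

The Sobolev function $\theta-\pi u$ takes values in $2\pi\Z$ on $E\cap B_r$. Its gradient vanishes there, so by the Poincar\'e inequality it is constant on each component. The same is true of $\theta+\pi u$ on $D\cap B_r$. By Lemma~\ref{lem:connected}, there are $r'>0$ and constants $c_1,c_2$ such that
\[
 \theta-\pi u=c_1\ \text{ in }E\cap B_{r'},\qquad \theta+\pi u=c_2\ \text{ in }D\cap B_{r'}.
\]
The trace can be computed from either side, so both identities hold for the traces on $\Sigma\cap B_{r'}$. Subtracting them, we see that $\chi_Z=Tu$ is $\sigma$-almost everywhere constant in $B_{r'}$. By Proposition~\ref{pro:positive} the constant is $1$. Since $A$ is closed and $\Sigma$ is the support of $\sigma$, we conclude that $\Sigma\cap B_{r'}\subset A$.
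\end{proof}

The main theorem follows.

\begin{thm}[Strong maximum principle]\label{thm:main}
Let $(X,d,\mu)$ be an $\RCD(K,N)$ space with $K\in\R$ and $N<\infty$. Let $F\subset E$ be minimizing in an open set $U\subset X$, and let $x_0\in\partial F\cap\partial E\cap U$. Then $F\cap B(x_0,r)=E\cap B(x_0,r)$ for some $r>0$.
\end{thm}

\begin{proof}
The closure of $D=U\setminus\overline E$ is a barrier at $x_0$ for the minimizing set $U\setminus\overline F$. By Theorem~\ref{thm:barrier}, $\partial F\cap B_r\subset\overline D$ for some $r\le1$. Thus $\partial F$ does not meet $E\cap B_r$, and $F\cap B_r$ is a union of components of $E\cap B_r$. Let $r'$ be as in Lemma~\ref{lem:connected}. Since $F$ meets $B_{r'}$, it contains $E\cap B_{r'}$.
\end{proof}

\section{Continuity and uniqueness in the Dirichlet problem}

Let $\Om\subsetneq X$ be a nonempty bounded open set. For a function $u$ on $\Om$ and $x\in\overline\Om$, set
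\[
 u^*(x)=\lim_{r\to0}\operatorname*{ess\,sup}_{B(x,r)\cap\Om}u,\qquad
 u_*(x)=\lim_{r\to0}\operatorname*{ess\,inf}_{B(x,r)\cap\Om}u .
\]
These functions are upper and lower semicontinuous, respectively. We say that $u$ \emph{attains} $f\in C(\dOm)$ if $u^*=u_*=f$ on $\dOm$.

\begin{defn}
A \emph{neck} of $\Om$ is a nonempty compact set $S\subset\Om$ that is a relatively open subset of $\partial E\cap\Om$ for some set $E$ minimizing in $\Om$.
\end{defn}

In a smooth manifold, a neck is a closed minimal hypersurface, possibly singular. Example~\ref{exa:neck} shows why necks have to be excluded. The next lemma, which applies whenever $X$ is simply connected, gives a topological condition that excludes them.

\begin{lem}\label{lem:no-necks}
Suppose that every continuous map $X\to\Sph^1$ has a continuous argument and that $X\setminus\Om$ is connected. Then $\Om$ has no necks.
\end{lem}

\begin{proof}
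Let $S\subset\Sigma=\partial E\cap\Om$ be a neck. Choose $a>0$ so that $W=\{\dist(\cdot,S)<2a\}$ satisfies $W\Subset\Om$ and $W\cap\Sigma=S$. On $W$ define the continuous function
\[
 s=\tfrac12+(\chi_E-\tfrac12)\min\{1,\dist(\cdot,S)/a\}.
\]
The map equal to $e^{2\pi is}$ in $W$ and to $1$ elsewhere is continuous, so it equals $e^{2\pi i\theta}$ with $\theta\in C(X)$. As $\theta$ is integer-valued on the connected set $X\setminus\Om$, we may assume that it vanishes there. Let $n=\theta+\chi_W(\chi_E-s)$. This integer-valued function is locally constant in $X\setminus S$ and has compact support in $\Om$, while $\chi_E-n=s-\theta$ is locally constant in $W$. So $\chi_E-n$ is a competitor for $\chi_E$ whose variation measure is the restriction of $\sigma$ to $\Om\setminus S$. Since $\sigma(S)>0$, this contradicts minimality.
\end{proof}

\begin{thm}\label{thm:comparison}
Suppose that $\Om$ has no necks, and let $u,v$ be of least gradient in $\Om$. If $u^*\le v_*$ on $\dOm$, then $u^*\le v_*$ in $\overline\Om$.

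Consequently, a function of least gradient that attains continuous boundary values has a representative in $C(\overline\Om)$. If $u_1,u_2$ are two such functions, attaining $f_1,f_2$, then
\begin{equation}\label{eq:stability}
 \max_{\overline\Om}|u_1-u_2|=\max_{\dOm}|f_1-f_2| .
\end{equation}
\end{thm}

\begin{proof}
Let $s<t$, and let $F$ and $E$ be the open representatives of the minimizing sets $\{u>t\}$ and $\{v>s\}$. The set $Y=\{x\in\overline\Om:u^*(x)\ge t,\ v_*(x)\le s\}$ is a compact subset of $\Om$, and it contains $(\overline F\cap\Om)\setminus E$. For open $V$ with $Y\subset V\Subset\Om$ we have
\[
 P(F\cap E,V)+P(F\cup E,V)\le P(F,V)+P(E,V),\qquad P(E,V)\le P(F\cup E,V).
\]
So $F'=F\cap E$ has no more perimeter in $V$ than $F$, and agrees with $F$ outside $Y$. Hence $F'$ is minimizing in $\Om$.

The set $\partial F'\cap\partial E\cap\Om$ lies in $Y$ and is compact. By Theorem~\ref{thm:main} it is relatively open in $\partial E\cap\Om$. As there are no necks, it is empty, that is, $\overline{F'}\cap\Om\subset E$. It follows that $F\setminus E=F\setminus\overline{F'}$ is open, and that its closure is a compact subset of $\Om$ disjoint from $\overline{F'}$. If $F\setminus E$ were nonempty, its boundary would be nonempty because $X$ is connected, and would be a neck contained in $\partial F$. Therefore $F=F'$ and $\overline F\cap\Om\subset E$.

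We have shown that $u^*(x)>t$ implies $v_*(x)\ge s$ for $x\in\Om$ and all $s<t$, which proves the first assertion. Comparison with constants shows that a function attaining continuous boundary values is bounded, and the choice $v=u$ gives $u^*=u_*$. Finally, \eqref{eq:stability} follows by comparing $u_1$ with $u_2\pm\max|f_1-f_2|$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also describes the discontinuities when necks are present. Let $u$ be of least gradient, $x\in\Om$, and $u_*(x)<s<t<u^*(x)$. Then $\partial\{u>s\}\cap\partial\{u>t\}\cap\Om$ contains $x$ and is relatively open in both boundaries. So $u$ jumps along a whole piece of a minimal boundary around $x$. If $u$ attains continuous boundary values, this piece is a neck.
\end{remark}

We now combine this with the existence theory of~\cite{LMSS}. There, $\dOm$ is said to have \emph{positive mean curvature} if there are $r_0>0$ and a non-decreasing positive function $\varphi$ with the following property. If $z\in\dOm$, $r<r_0$ and $B(z,r)$ has finite perimeter, then every minimizer of $\|Dv\|(\overline\Om)$ subject to $v=\chi_{B(z,r)}$ outside $\Om$ equals $1$ almost everywhere in $B(z,\varphi(r))$. Let $\Hcal$ denote the Hausdorff measure of codimension one.

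\begin{cor}\label{cor:SWZ}
Let $X$ be an $\RCD(K,N)$ space in which the doubling and $1$-Poincar\'e inequalities hold at all scales, as is the case if $K\ge0$ or $X$ is compact. Let $\Om$ be a bounded domain without necks such that $\mu(X\setminus\Om)>0$, $\Hcal(\dOm)<\infty$, and $\dOm$ has positive mean curvature. Then every $f\in C(\dOm)$ is attained by exactly one function $u$ of least gradient in $\Om$, and $u\in C(\overline\Om)$. If $f$ is the restriction of a function in $\BV_\loc(X)\cap C(X)$, then $u$ is the unique minimizer of $\|Dv\|(\Om)$ among $v\in\BV(\Om)$ with trace $f$ $\Hcal$-almost everywhere on $\dOm$.
\end{cor}

\begin{proof}
For $f\in\BV_\loc(X)\cap C(X)$ a minimizer exists by~\cite[Theorem~4.11]{LMSS}, and every minimizer attains $f$ by~\cite[Proposition~4.15]{LMSS} and its proof. Theorem~\ref{thm:comparison} gives continuity and uniqueness. A general $f\in C(\dOm)$ is a uniform limit of Lipschitz functions. By~\eqref{eq:stability} the corresponding solutions converge uniformly on $\overline\Om$, and the limit is of least gradient.
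\end{proof}

In $\R^n$, estimates at the boundary are carried into the domain by translating the solution. For $K\ge0$, Theorem~\ref{thm:barrier} gives the same conclusion.

\begin{prop}
Suppose that $K\ge0$ and that $\Om$ has no necks. If $u\in C(\overline\Om)$ is of least gradient in $\Om$, then for all $x,y\in\overline\Om$,
\[
 |u(x)-u(y)|\le M:=\max\{|u(x')-u(z)|:x'\in\overline\Om,\ z\in\dOm,\ d(x',z)\le d(x,y)\}.
\]
\end{prop}

\begin{proof}
Otherwise we may choose $u(y)<s<t<u(x)$ with $t-s>M$. Let $F$ and $D$ be the open representatives of $\{u>t\}$ and $\{u<s\}$. Then $\ell=\dist(F,D)$ satisfies $0<\ell\le d(x,y)$. By the definition of $M$, any two points of $\overline F$ and $\overline D$ at distance $\ell$ both lie in $\Om$.

The set $A=\{\dist(\cdot,F)\le\ell\}$ is the closure of $\{\dist(\cdot,F)<\ell\}$, so it misses $D$. Thus $Z=A\cap\overline D$ is a nonempty compact subset of $\partial D\cap\Om$. For points near $Z$, all nearest points of $\overline F$ lie in $\Om$, by compactness. So Theorem~\ref{thm:known}(c) with $\kappa=0$ shows that $\dist(\cdot,F)$ is superharmonic near $Z$. Since $\dist(\cdot,A)=\dist(\cdot,F)-\ell$ in $D$, the set $A$ is a barrier for $\Om\setminus\overline D$ at each point of $Z$. By Theorem~\ref{thm:barrier}, $Z$ is a neck, which is a contradiction.
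\end{proof}

Finally, we return to weighted Euclidean spaces. A function $w$ is \emph{locally semiconcave} if near each point $w-L|x|^2$ is concave for some $L\ge0$. This includes all functions of class $C^{1,1}$, as well as minima of finitely many of them.

\begin{cor}\label{cor:weights}
Let $\Om\subset\R^n$ be a bounded open set with connected complement, and let $w\colon\Om\to(0,\infty)$ be locally semiconcave. Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:comparison} hold for local minimizers of $\int w\,|Du|$ in $\Om$.
\end{cor}

\begin{proof}
For smooth $w$, the Bakry--\'Emery Ricci tensor of the measure $w\,dx$ with dimension parameter $n+1$ is $-\Hess w/w$. By mollification and the stability of the RCD condition, each closed ball in $\Om$, with the Euclidean distance and the measure $w\,dx$, is therefore an $\RCD(K,n+1)$ space for some $K$. This gives Theorem~\ref{thm:main}, which is a local statement. The proofs of Lemma~\ref{lem:no-necks} and Theorem~\ref{thm:comparison} use only this statement, local properties of minimizers inside $\Om$, and the topology of the ambient space, here $\R^n$.
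\end{proof}

\section{Counterexamples}

We close with three elementary examples showing the role of each hypothesis. In each of them, minimality follows from a calibration, that is, a divergence-free vector field which is dominated by the integrand and realizes it on the given boundaries.

\begin{exa}[No lower Ricci bound]
This example is in the spirit of those in~\cite{JMN,LMSS}. Let $1<p<2$, and give $\R^2$ the weight $w(x,y)=(1+|y|^p)^{1/2}$. It is locally of class $C^{1,p-1}$ but is not semiconcave along $y=0$. The field $(-|y|^{p/2},1)$ is divergence free and has length $w$. It calibrates $\{y>\gamma(x)\}$ whenever $\gamma'=|\gamma|^{p/2}$. The solutions $\gamma=0$ and $\gamma(x)=((1-p/2)x_+)^{2/(2-p)}$ give nested minimizing sets whose boundaries share a half-line and separate at the origin. So Theorem~\ref{thm:main} fails for weights of class $C^{1,\alpha}$, for every $\alpha<1$.
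\end{exa}

\begin{exa}[Non-Riemannian spaces]
The plane with the maximum norm and Lebesgue measure satisfies the curvature-dimension condition $\mathrm{CD}(0,2)$. Its perimeter has the integrand $|\nu_1|+|\nu_2|$. The constant field $(1,1)$ calibrates both the quadrant $\{x>0,\ y>0\}$ and the half-plane $\{x+y>0\}$. These sets are nested, and their boundaries meet only at the origin. Thus RCD cannot be replaced by CD in Theorem~\ref{thm:main}.
\end{exa}

\begin{exa}[Necks]\label{exa:neck}
Give $\R\times\Sph^1$ the metric $dt^2+a(t)^2d\vartheta^2$, where $a\ge1$ is smooth, equals $1$ on $[-1,1]$, and is constant for large $|t|$. Let $\Om=\{|t|<2\}$. Choosing $\pm a'(\pm2)>0$ makes $\dOm$ strictly convex. The field $a^{-1}\partial_t$ calibrates every non-decreasing function of $t$ that equals $0$ for $t<-1$ and $1$ for $t>1$. All these functions are of least gradient and attain the same boundary values, and some are discontinuous. The circles $\{t=c\}$ with $|c|\le1$ are necks of $\Om$.
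\end{exa}

\end{document}
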